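# The identity problem for 3×3 and the freeness problem for 2×2 integer matrices are undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether some product of given matrices in $\mathrm{SL}_3(\mathbb Z)$ is the identity, and that no algorithm decides whether given $2\times2$ matrices with positive integer entries freely generate a semigroup. In both cases this was the last open dimension. We also construct fixed finitely generated subsemigroups of $\mathbb Z^2\rtimes \mathrm{SL}_2(\mathbb Z)\le \mathrm{SL}_3(\mathbb Z)$ and of $\mathrm{GL}_2(\mathbb Q)$ with undecidable membership. Finally, we show that the identity, group and freeness problems are undecidable in the braid group $B_4$, which settles the remaining questions of Ko and Potapov.

## 1. Introduction

For a finite list $X$ of elements of a monoid, let $\langle X\rangle$ be the set of nonempty products of members of $X$. We consider four problems.

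- **Membership:** does a given element lie in $\langle X\rangle$?
- **Identity:** is $1\in\langle X\rangle$?
- **Group:** is $\langle X\rangle$ a group?
- **Freeness:** do distinct words over $X$ have distinct products?

Inside a group, $1\in\langle X\rangle$ holds exactly when some nonempty sublist generates a group. So undecidability of the identity problem implies undecidability of the group problem.

### Previous results

**Braids.** Ko and Potapov [15] showed that all four problems are decidable in $B_3$ and undecidable in $B_5$, and asked about $B_4$. Gray and Nyberg-Brodda [10] proved that membership is undecidable in $B_4$, and left the identity and group problems open. Freeness in $B_4$ also remained open.

The difficulty is that the usual reductions from Post's problem need a direct product of two free monoids of rank two, and $B_4$ contains none. The same obstacle arises in two older questions: this product embeds neither in $\mathrm{SL}_3(\mathbb Z)$ [14] nor in the $2\times 2$ complex matrices [2].

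**Identity and membership.** The identity problem for integer matrices is decidable in dimension 2 (Choffrut and Karhumäki [3]) and undecidable in dimension 4 (Bell and Potapov [1]). Paterson's undecidability theorem in dimension 3 [18] relies on singular matrices. Inside $\mathrm{SL}_3(\mathbb Z)$ the known results were positive. Membership is decidable in the Heisenberg group [4], and the identity and group problems are decidable in $\mathbb Z^2\rtimes\mathrm{SL}_2(\mathbb Z)$ (Dong [7]). Dong's survey [8] lists membership, identity and the group problem in $\mathrm{SL}_3(\mathbb Z)$ as open, as well as membership in $\mathbb Z^2\rtimes\mathrm{SL}_2(\mathbb Z)$ and in $\mathrm{GL}_2(\mathbb Q)$.

**Freeness and dimension two.** Freeness is undecidable for nonnegative $3\times3$ integer matrices (Klarner, Birget and Satterfield [13]). Dimension 2 was open [2, 3]. Membership is decidable for nonsingular $2\times2$ integer matrices [19], with partial extensions to $\mathrm{GL}_2(\mathbb Q)$ [6]. Recently Quartz, Shevchenko, De Sterck and Liu [20] proved that mortality, that is, membership of the zero matrix, is undecidable for $2\times2$ integer matrices.

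### New results

**Theorem A.**
1. The identity, group and freeness problems are undecidable in $\mathrm{SL}_3(\mathbb Z)$, even for a bounded number of generators.
2. The subgroup $\mathbb Z^2\rtimes\mathrm{SL}_2(\mathbb Z)$ contains a fixed finitely generated semigroup with undecidable membership.

**Theorem B.**
1. There is a fixed finite list of $2\times2$ matrices with positive integer entries for which it is undecidable, given one more such matrix, whether the extended list is free.
2. $\mathrm{GL}_2(\mathbb Q)$ contains a fixed finitely generated semigroup with undecidable membership.

**Theorem C.** The identity, group and freeness problems are undecidable in $B_4$.

Thus for $d\times d$ integer matrices the identity problem is decidable exactly when $d\le2$, and freeness exactly when $d=1$. Each of the four problems is decidable in $B_n$ exactly when $n\le 3$.

### Methods and credit

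For Theorem A we write elements of $\mathbb Z[\sqrt2]\cong\mathbb Z^2$ in base a large unit. Galois conjugation is a linear map that reverses digit strings. Two reversals give a shift, so we can compare a string with an arbitrarily distant shift of itself. All intermediate products have bounded digits, which lets a ping-pong argument remove the finite control.

For Theorem B, two products of Möbius maps check alternate steps of a counter machine. The counters are read from valuations at two primes.

Several tools are borrowed. Encoding an edge of an automaton as $x_ugx_v^{-1}$ is standard [16], and several copies of one instance are used for the identity problem in [1]. Ping-pong with proximal matrices is due to Tits [21]. Checking odd and even steps separately is classical in language theory [11]. Recording states by integer translations, testing digits modulo a prime, and the maps $z/(1+cz)$ all appear in [20], although we use no result of that paper.

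## 2. Removing the states of an automaton

An *automaton* over a group $G$ is a finite directed graph with edges labelled in $G$, an initial vertex and a different final vertex. We require every vertex to lie on a *successful* path, meaning a path from the initial to the final vertex. The label of a path is the product of its edge labels. We write $|\mathcal A|$ for the set of labels of successful paths of $\mathcal A$.

Call $\mathcal A$ *injective* if distinct successful paths have distinct labels. Then any two distinct paths with the same endpoints have distinct labels, since both can be extended by the same prefix and suffix. In particular, no nonempty closed path has label $1$.

Let $\Pi\subseteq G$ and $x_1,\dots,x_r\in G$. Consider expressions
$$y_0g_1y_1\cdots g_my_m\qquad(m\ge0),$$
where the $y_j$ are formal letters $x_i^{\pm1}$ and $g_j\in\Pi\cup\{1\}$. An expression is *reduced* if there is no $j$ with $g_j=1$ and $y_j=y_{j-1}^{-1}$. We call $x_1,\dots,x_r$ *free over* $\Pi$ if no reduced expression equals $1$ in $G$. The set $\Pi$ need not be a subgroup.

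Given a labelled graph and distinct letters $x_v$ for its vertices, the *encoding* of the graph is the list of elements $x_ugx_v^{-1}$, one for each edge $u\to v$ with label $g$. Any word in the edges splits uniquely into maximal paths. If the $i$-th path goes from $u_i$ to $v_i$ and has label $g_i$, the encoded product is
$$(x_{u_1}g_1x_{v_1}^{-1})\cdots(x_{u_k}g_kx_{v_k}^{-1}),\qquad v_i\ne u_{i+1}.\tag{1}$$

Finally, let $\mathcal B^{-1}\mathcal A$ be obtained by reversing $\mathcal B$, inverting its labels, and joining its new final vertex to the initial vertex of $\mathcal A$ by an edge labelled $1$. Then $|\mathcal B^{-1}\mathcal A|=|\mathcal B|^{-1}|\mathcal A|$.

**Lemma 1.** Let $\mathcal A,\mathcal B$ be injective automata with $N$ vertices in total. Suppose $\Pi$ contains all $g^{\pm1}h^{\pm1}$, where $g,h$ are labels of possibly empty paths. Given $2N+1$ elements free over $\Pi$, one can write down lists $X,Y$ such that
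$$|\mathcal A|\cap|\mathcal B|\ne\emptyset\iff 1\in\langle X\rangle\iff Y\text{ is not free}.$$
Their lengths depend only on the underlying graphs.

*Proof. The list $X$.* Put $\mathcal C=\mathcal B^{-1}\mathcal A$. Its path labels lie in $\Pi$, and no nonempty closed path has label $1$. Reserve one letter $z$. Take two copies of $\mathcal C$, and join the final vertex of each to the initial vertex of the other. Label these two edges $z$ and $z^{-1}$. Let $X$ be the encoding of this graph.

If $1\in|\mathcal C|$, some nonempty closed path has label $zz^{-1}$, so $1\in\langle X\rangle$.

Suppose $1\notin|\mathcal C|$. A nonempty path from $u$ to $v$ contributes to (1) a factor
$$x_u\,h_0z^{\pm1}h_1\cdots z^{\pm1}h_j\,x_v^{-1},\qquad h_i\in\Pi .$$
Here $h_1,\dots,h_{j-1}$ lie in $|\mathcal C|$, so they are nontrivial. If $j=0$ and $u=v$, then $h_0\neq1$. Hence (1) is reduced, and is not $1$.

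*The list $Y$.* Join $\mathcal A$ and $\mathcal B$ in parallel, using new initial and final vertices and four edges labelled $1$. Let $Y$ be the encoding. A common element of $|\mathcal A|$ and $|\mathcal B|$ gives a relation.

If there is no common element, the new automaton is injective. Suppose two distinct words have the same product, and cancel their common initial maximal paths. If one word is now empty, the other gives a reduced expression equal to $1$, which is impossible.

Otherwise their first maximal paths differ. Multiply the inverse of one product (1) by the other. If the first paths start at different vertices, the result is reduced. If they start at the same vertex, the middle collapses to $x_v(g^{-1}g')x_{v'}^{-1}$. By injectivity $v\neq v'$ or $g\ne g'$, so the result is again reduced. Both cases are impossible. ∎

## 3. Three-by-three matrices

### 3.1 An undecidable shift problem

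Fix a Turing machine whose tape is infinite to the left only, and computable words $I_n$, such that it is undecidable whether the machine halts from the configuration $\cdots\square\square I_n$. When it does, we say that it *halts on $n$*.

Write configurations as finite words over an alphabet $\Gamma$, with one letter marking the head and state. Write $c\vdash c'$ for one step between configurations of equal length.

Let $\Sigma=(\Gamma\cup\{\#,0\})^2$, where $\#$ and $0$ are new symbols. Let $(u\,|\,v)$ denote the word over $\Sigma$ with top track $u$ and bottom track $v$. Define a regular language $\mathcal L$ and words $w_n$ by
$$\mathcal L=\{(0\cdots0\,|\,c\#):c\text{ halting}\}\cdot\{(c'\#\,|\,c\#):c\vdash c'\}^*\cdot(\square\,|\,0)^*,\qquad w_n=(I_n\#\,|\,0\cdots0).$$
Extend a word $d_0\cdots d_{m-1}$ by setting $d_j=(0|0)$ for all other $j\in\mathbb Z$. Call it *$h$-matched* if $\operatorname{bottom}(d_{j-h})=\operatorname{top}(d_{j+h})$ for all $j\in \mathbb Z$.

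**Lemma 2.** The machine halts on $n$ if and only if some word in $\mathcal Lw_n$ is $h$-matched for some $h\ge1$.

*Proof.* A word in $\mathcal Lw_n$ has top and bottom tracks
$$0\cdots0\;c_k'\#\cdots c_1'\#\;\square^jI_n\#\qquad\text{and}\qquad c\#\;c_k\#\cdots c_1\#\;0\cdots0,$$
where $c$ is halting and $c_i\vdash c_i'$. If the word is matched, the tracks agree after zeros are deleted. So $(c_1,\dots,c_k,c)=(\square^jI_n,c_1',\dots,c_k')$, which is a halting computation.

Conversely, pad the configurations of a halting computation to a common length $2h-1$. The corresponding word is $h$-matched. ∎

### 3.2 Two automata over the affine group

Identify $\mathbb Z[\sqrt2]$ with $\mathbb Z^2$ using the basis $1,\sqrt2$, and write $\bar z$ for the Galois conjugate of $z$. The affine map $z\mapsto f(z)+r$, with $f\in\mathrm{SL}_2(\mathbb Z)$, is identified with $\begin{pmatrix}f&r\\0&1\end{pmatrix}\in\mathrm{SL}_3(\mathbb Z)$. Put
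$$\alpha=2+\sqrt2,\qquad B(z)=\alpha z+\bar z .$$
The matrix of $B$ is $\begin{pmatrix}3&2\\1&1\end{pmatrix}\in\mathrm{SL}_2(\mathbb Z)$.

Identify the letter $(0|0)$ with the integer $0$, and the other letters of $\Sigma$ with $1,100,100^2,\dots$. Define
$$\Phi(a,b,c,d)=\alpha^2a+b+\alpha c+\bar\alpha d=(6a+b+2c+2d)+(4a+c-d)\sqrt2 .$$

*The map $\Phi$ is injective on $\Sigma^4$.* Indeed, a difference of two values has the form $\sum_i100^i\Phi(\varepsilon_i)$ with $\varepsilon_i\in\{-1,0,1\}^4$. Both coordinates of $\Phi(\varepsilon_i)$ are at most $11$ in absolute value, so the sum vanishes only if every term does. On $\{-1,0,1\}^4$, the equation $4a+c-d=0$ gives $a=0$ and $c=d$. Then $b+4c=0$ gives $b=c=0$.

Put
$$\Delta=\Phi(\Sigma^4),\qquad E=\{\Phi(a,b,c,d): a,b,c,d\in\Sigma,\ \operatorname{bottom}(a)=\operatorname{top}(b)\}.$$
Then $0\in E$, and $\Delta$ contains $\Sigma$ and the numbers $\alpha^2,\alpha,\bar\alpha$.

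Let $t$ be a large power of $3+2\sqrt2$, to be fixed in §3.4. Note that $\bar t=t^{-1}$. Since $\Delta$ is finite, domination by the leading term gives the following for all large $t$.

> **(U)** A real number has at most one finite expansion $\sum_{j\in\mathbb Z}e_jt^j$ with all $e_j\in\Delta$.

Let $T(z)=tz$. For a word over $\Delta$ define the affine map
$$[e_0\cdots e_{m-1}](z)=\sum_{j=0}^{m-1}e_jt^j+t^mz .$$
Then $[uv]=[u][v]$ and $[0]=T$. For $h\ge1$ let $R_h=BT^hB$. Direct calculation gives
$$T^iR_hT^m(z)=(\alpha^2t^{i+m+h}+t^{i+m-h})\,z+(\alpha t^{i-m+h}+\bar\alpha t^{i-m-h})\,\bar z .\tag{2}$$
In particular, for a finitely supported sequence $d_j\in\Sigma$,
$$R_h\Big(\sum_jd_jt^j\Big)=\sum_j\Phi(d_{j-h},d_{j+h},d_{h-j},d_{-h-j})\,t^j .\tag{3}$$

Define two automata by the labels of their successful paths:
$$\mathcal A:\ \ BT^hB\,[w],\qquad\qquad \mathcal B:\ \ T^{-k}\,[e]\,T^{-l}\,BT^hB\,T^m .$$
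Here $h\ge1$, $w\in\mathcal L$, $k,l,m\ge0$, and $e$ is a nonempty word over $E$ whose first and last letters are nonzero.

Build them by concatenating deterministic automata for the individual factors, using edges labelled $1$. Successful paths then correspond bijectively to choices of the parameters. A nonempty closed path stays within one factor, so the linear part of its label is a nonzero power of $T$.

Let $\mathcal A_n$ be $\mathcal A$ followed by one edge labelled $[w_n]$. The underlying graphs depend on neither $t$ nor $n$.

**Lemma 3.** Assume (U). Then $\mathcal A_n$ and $\mathcal B$ are injective, and $|\mathcal A_n|\cap|\mathcal B|\ne\emptyset$ if and only if the machine halts on $n$.

*Proof.* The map (2) determines its coefficients of $z$ and $\bar z$. By (U), it therefore determines $i,h,m$.

For $\mathcal A_n$, the linear part of a label thus determines $h$ and the length of $w$. The translation part then determines $w$, by (U). For $\mathcal B$, the translation part determines $k$ and $e$, and the linear part then determines $l,h,m$. This proves injectivity.

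Let $ww_n=d_0\cdots d_{m-1}$, and let $e_j$ be the coefficient of $t^j$ in (3). The translation part of $R_h[ww_n]$ is $\sum e_jt^j$. Since $\Phi$ is injective, all $e_j$ lie in $E$ exactly when $ww_n$ is $h$-matched.

If $R_h[ww_n]\in|\mathcal B|$, then (U) gives $e_j\in E$ for all $j$. So the machine halts on $n$, by Lemma 2.

Conversely, suppose $ww_n$ is $h$-matched. By (3), the set $\{j:e_j\ne0\}$ is finite, nonempty and symmetric about $0$. Let $k$ be its maximum. Then $T^{-k}[e_{-k}\cdots e_k]T^{-k-1}$ is translation by $\sum e_jt^j$, so
$$R_h[ww_n]=T^{-k}[e_{-k}\cdots e_k]T^{-k-1}R_hT^m\in|\mathcal B|.\qquad∎$$

### 3.3 Ping-pong for matrices with bounded digits

For a finite set $\mathcal M$ of real $d\times d$ matrices, let $\Pi_t(\mathcal M)$ be the set of $g\in\mathrm{SL}_d(\mathbb Z)$ that are finite sums $\sum_{j\in\mathbb Z}t^jM_j$ with $M_j\in\mathcal M\cup\{0\}$.

A *block* is $B^{\pm1}$ or $[w]^{\pm1}$, where $w$ is a word over $\Delta$ of any length.

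**Lemma 4.** For each $k$ there are finite sets $\mathcal M_3,\mathcal M_2$, independent of $t$, such that every product of at most $k$ blocks lies in $\Pi_t(\mathcal M_3)$ and has linear part in $\Pi_t(\mathcal M_2)$.

*Proof.* Let $P_\pm$ be the eigenprojections of multiplication by $\sqrt2$ on $\mathbb R^2$, so that $T^j=t^jP_++t^{-j}P_-$. The linear part of a block is thus a sum of at most two monomials in $t$, with coefficients in a fixed finite set.

The translation part of a block is $\sum_jT^je_j$ with $e_j\in\pm\Delta$. Its coefficient of $t^j$ is $P_+e_j+P_-e_{-j}$, which also lies in a fixed finite set.

The linear part of a product of at most $k$ blocks is therefore a sum of at most $2^k$ monomials. Its translation part is a sum of at most $k$ terms, each of which is such a linear part applied to the translation part of one block. So every coefficient is a sum of boundedly many members of a fixed finite set. ∎

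**Lemma 5.** Let $d\in\{2,3\}$ and $r\ge1$, and let $\mathcal M$ be a finite set of real $d\times d$ matrices. There are $x_1,\dots,x_r\in\mathrm{SL}_d(\mathbb Z)$ whose images in $\mathrm{PSL}_d(\mathbb Z)$ are free over the image of $\Pi_t(\mathcal M)$ for all sufficiently large $t$.

*Proof.* Let $\mathcal M'$ be the set of nonscalar members of $\mathcal M$.

*Step 1: leading terms.* Let $g\in\Pi_t(\mathcal M)$ have highest nonzero term $t^jM_j$. Then $t^{-j}g=M_j+O(1/t)$, with a constant depending only on $\mathcal M$.

Suppose $M_j=cI$. Taking determinants gives $t^{-jd}=c^d+O(1/t)$. There are finitely many possible $c\neq0$, so $j=0$ when $t$ is large. The integer matrix $g$ is then within $O(1/t)$ of a scalar matrix, so it is scalar.

Hence, for any $\eta>0$ and all large $t$, every nonscalar $g\in\Pi_t(\mathcal M)$ is a multiple of a matrix within distance $\eta$ of $\mathcal M'$.

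*Step 2: general position.* Let $\gamma=\begin{pmatrix}2&1\\1&1\end{pmatrix}$ if $d=2$, and its direct sum with $(1)$ if $d=3$. Each conjugate $\lambda$ of $\gamma^{\pm1}$ has a dominant eigenvector $p_\lambda$. Let $\ell_\lambda$ be a linear form whose kernel is the sum of the other eigenspaces. On projective space, $\lambda^N$ converges to the point $[p_\lambda]$, uniformly on compact sets that avoid $\ker\ell_\lambda$.

We choose $\gamma_i=h_i\gamma h_i^{-1}$ so that, for all $\lambda,\mu\in\{\gamma_1^{\pm1},\dots,\gamma_r^{\pm1}\}$,
$$\ell_\lambda(Mp_\mu)\ne0\quad(M\in\mathcal M'),\qquad\qquad \ell_\lambda(p_\mu)\ne0\quad\text{unless }\mu=\lambda^{-1}.\tag{4}$$
Each condition says that a polynomial in $(h_1,\dots,h_r)$ is nonzero. None of these polynomials vanishes identically on $\mathrm{SL}_d(\mathbb R)^r$:

- If $\lambda,\mu$ have different indices, then $\ell_\lambda$ and $p_\mu$ vary independently.
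- If they have the same index, the pair $([p_\mu],\ker\ell_\lambda)$ ranges over all nonincident point–hyperplane pairs when $\mu=\lambda$, and over all incident pairs when $\mu=\lambda^{-1}$. The second condition is then automatic. For the first, choose $p$ with $p$ and $Mp$ independent. Then choose $\ell$ with $\ell(Mp)=1$ and with $\ell(p)=1$ or $0$, respectively.

Since $\mathrm{SL}_d(\mathbb Z)^r$ is Zariski dense in the irreducible variety $\mathrm{SL}_d^{\,r}$, some integer matrices $h_i$ satisfy all of (4).

*Step 3: ping-pong.* Choose a projective point $o$ outside every $\ker\ell_\lambda$ and different from every $[p_\lambda]$. Choose $\eta>0$ and compact neighbourhoods $U_\mu\not\ni o$ of the points $[p_\mu]$. Take them so small that (4) persists when $p_\mu$ is replaced by a vector representing a point of $U_\mu$, and $M$ by a matrix $M'$ at distance at most $\eta$ from $\mathcal M'$. Then
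$$K_\lambda=\{o\}\ \cup\bigcup_{\mu\ne\lambda^{-1}}U_\mu\ \cup\ \bigcup_{M',\,\mu}M'U_\mu$$
is compact and avoids $\ker\ell_\lambda$. Choose $N$ with $\lambda^NK_\lambda\subseteq U_\lambda$ for all $\lambda$, and put $x_i=\gamma_i^N$.

Let $t$ be large enough for Step 1. By induction from the right, a reduced expression whose first letter is $\lambda^N$ sends $o$ into $U_\lambda$. So it is nontrivial in $\mathrm{PSL}_d(\mathbb Z)$. ∎

### 3.4 Proof of Theorem A

Every path label of $\mathcal A_n$ is a product of at most four blocks, and every path label of $\mathcal B$ is a product of at most seven. Take $\mathcal M_2,\mathcal M_3$ from Lemma 4 with $k=14$. Apply Lemma 5 for $d=2$ and $d=3$ with $r=2N+1$, where $N$ is the total number of vertices of $\mathcal A_n$ and $\mathcal B$. Now fix $t$ large enough for both applications and for (U). None of these choices depends on $n$.

Since $\mathrm{PSL}_3(\mathbb Z)=\mathrm{SL}_3(\mathbb Z)$, Lemmas 1 and 3 prove part 1.

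For part 2, let $\mathcal C=\mathcal B^{-1}\mathcal A$, with initial vertex $s$ and final vertex $f$. By Lemma 3, the machine halts on $n$ exactly when $[w_n]^{-1}\in|\mathcal C|$. Let $X$ be the encoding of $\mathcal C$ using the letters $x_v\in\mathrm{SL}_2(\mathbb Z)$, regarded as affine maps. This is a fixed list in $\mathbb Z^2\rtimes\mathrm{SL}_2(\mathbb Z)$. It suffices to show that
$$[w_n]^{-1}\in|\mathcal C|\iff x_s[w_n]^{-1}x_f^{-1}\in\langle X\rangle .$$
The forward implication is clear. For the converse, suppose that, in the notation of (1),
$$x_f[w_n]x_s^{-1}\,(x_{u_1}g_1x_{v_1}^{-1})\cdots(x_{u_k}g_kx_{v_k}^{-1})=1 .$$
Project to $\mathrm{PSL}_2(\mathbb Z)$, where nonempty closed paths still have nontrivial labels.

If $u_1\ne s$, the projected expression is reduced. So $u_1=s$, and the expression becomes $x_f([w_n]g_1)x_{v_1}^{-1}\cdots$, where $[w_n]g_1$ is a product of at most twelve blocks. This can fail to be reduced only if $v_1=f$ and $[w_n]g_1$ has trivial image.

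The product of the remaining $k-1$ factors then has trivial image. It is reduced if it is nonempty, so $k=1$. The original equation now says that $g_1=[w_n]^{-1}$, and $g_1$ labels a successful path. ∎

## 4. Two-by-two matrices

The notation of this section is independent of Section 3. We regard $\mathrm{PGL}_2(\mathbb Q)$ as a group of Möbius maps.

### 4.1 The construction

By Minsky's theorem [17], there is a deterministic two-counter machine with states $1,\dots,K$ and the following properties. The run from $(1,2^n,0)$ either is infinite or halts at $(K,0,0)$, and it is undecidable which happens. Each step changes the counters by at most one. The instruction applied depends only on the state and on which counters are zero.

Let $a,b$ be commuting symbols; they will become rational numbers below. Put $\mu=a^{2K}b$. The *code* of a configuration $(k,i,j)$ is the monomial $\mu\,a^{Ki+k}b^j$. Let $s_*$ be the code of $(K,0,0)$.

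If the configuration with code $s$ has a successor with code $s'$, put $\nu(s)=\mu s'/s$. The function $\nu$ takes finitely many values, all of the form $a^xb^y$ with $x\ge1$ and $y\ge0$. Let $s_0,s_1,\dots$ be the codes of the run on input $n$, and put $\nu_k=\nu(s_k)$. Note that $\nu_0$ does not depend on $n$.

There is a finite partial deterministic automaton $\mathcal D$ over $\{a,b\}$, with initial vertex $o$, such that:

- it reads every word of $a^*b^*$ from $o$, and all its paths spell words in $a^*b^*$;
- the vertex reached on $s=a^xb^y$ tells whether $s=s_*$ and whether $\nu(s)$ is defined, and gives $\nu(s)$ when it is.

For each value $\nu$, let $\mathcal D_\nu$ be the two-vertex deterministic automaton for $a^*b^*$, with initial vertex $o_\nu$.

Define Möbius maps
$$T_s(z)=sz,\qquad U_s(z)=z-\frac{2s}{\mu},\qquad C(z)=\frac1{1+\mu^2z},\qquad L(z)=\frac z{1-2\mu z},$$
$$F_\nu(z)=2+\nu\,C(L(z)),\qquad H=T_{s_*}^{-1}L^{-1}T_{s_*}CL .$$
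They satisfy
$$LT_sC=T_sCU_s,\tag{5}$$
$$U_{s_k}T_{s_k/\mu}F_{\nu_k}=T_{s_{k+1}}CL.\tag{6}$$
For (5), the reciprocal of either side at $z$ is $(1+\mu^2z)/s-2\mu$. Identity (6) follows from $s_k\nu_k/\mu=s_{k+1}$.

**The graph.** Take two copies, indexed by $\varepsilon\in\{0,1\}$, of the disjoint union of $\mathcal D$ and all the $\mathcal D_\nu$. Label their $a$-edges $T_a$ and their $b$-edges $T_b$, and call these *scaling edges*. In copy $\varepsilon$, add the following *exit edges*:

- from each vertex of $\mathcal D$ that indicates a value $\nu$, an edge to $o_\nu^\varepsilon$ labelled $C$;
- from both vertices of each $\mathcal D_\nu$, an edge to $o^\varepsilon$ labelled $F_\nu$;
- from the vertex of $\mathcal D$ that indicates $s_*$, an edge to $o^{1-\varepsilon}$ labelled $H$.

Each vertex has at most one outgoing exit edge. Finally, add a new *start vertex* with two *start edges*: one to $o^0_{\nu_0}$ labelled $T_aU_{s_0}$, and one to $o^1$ labelled $T_aL$.

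Scaling and start edges have *type* $0$, edges labelled $C$ or $H$ have type $1$, and edges labelled $F_\nu$ have type $2$.

**The generators.** Number the vertices $1,\dots,V$. Put $\xi_v=10^v$ for each vertex, $\xi_0=0$, and $M=10^{V+1}$. To an edge $e:u\to v$ with label $g$ assign
$$G_e(z)=\xi_u+g(z-\xi_v).$$
For any word $w=e_1\cdots e_m$ in the edges, put $G_w=G_{e_1}\cdots G_{e_m}$. Write $A_n$ and $A'$ for the generators of the first and second start edges. Only $A_n$ depends on $n$.

**The numbers.** Choose distinct primes $p,q>M^2$. Put $P=p^{q-1}$, $Q=q^{p-1}$, and
$$a=P^2Q/R,\qquad b=PQ^2/R,$$
where $R\equiv1\pmod{pq}$ is a large positive integer. As $R\to\infty$, each label converges to its type, uniformly on the real interval $[-M,M]$ and uniformly in $n$. Fix $R$ so large that every label maps $[-M,M]$ into $[-1,3]$.

Let $\mathcal O$ be the ring of rationals with denominator prime to $pq$, and write $\equiv$ for congruence modulo $pq\mathcal O$. By the formulas above, a label of type $\rho$ maps every $p$-integral rational into the class of $\rho$ modulo $p$, and likewise for $q$. In particular, it maps $\mathcal O$ into $\rho+pq\mathcal O$.

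### 4.2 Reading a word

**Lemma 6.** Suppose $\sum_i\sigma_iz_i=0$ is a nonempty finite sum. Assume the $\sigma_i$ are monomials in $a,b$, and $z_i\equiv r_i$ for integers $r_i$ with $\sum|r_i|<M$. Then $\sum_{i\in I}r_i=0$ for some nonempty set $I$. If there is only one such $I$, the monomials $\sigma_i$ with $i\in I$ are equal.

*Proof.* Each monomial is a power of $p$ times a unit congruent to $1$ modulo $p$. Let $I$ be the set of indices at which $v_p(\sigma_i)$ is least. Then $\sum_Ir_i$ is divisible by $p$, so it is zero. The same argument applies to $q$.

If $I$ is unique, the $\sigma_i$ with $i\in I$ therefore have the same valuations at both primes. The valuations of $a^xb^y$ determine $2x+y$ and $x+2y$, hence $x$ and $y$. ∎

From now on, each word $w$ comes with a *seed* $z_0\equiv0$, which its suffixes inherit. If the first edge of $w$ starts at $u$ and has type $\rho$, then $G_w(z_0)\equiv\xi_u+\rho$. If $w$ is empty, then $G_w(z_0)\equiv\xi_0$. Put
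$$\operatorname{val}_v(w)=G_w(z_0)-\xi_v .$$
For an edge $e:u\to v$ with label $g$, we have $\operatorname{val}_u(ew)=g(\operatorname{val}_v(w))$.

Let $v$ be a vertex in one of the two copies. To *read $w$ from $v$*, write $w=\pi\tilde w$, where $\pi$ is the longest, possibly empty, prefix that is a path of scaling edges starting at $v$. Suppose $\pi$ has label $T_\sigma$ and ends at $\tilde v$. Then
$$\operatorname{val}_v(w)=\sigma z,\qquad z=\operatorname{val}_{\tilde v}(\tilde w).$$
The number $z$ is congruent to an integer, which we call the *digit* of the reading. There are two cases.

- The word $\tilde w$ begins with the exit edge at $\tilde v$. The digit is its type, $1$ or $2$.
- The word $\tilde w$ is empty or begins at another vertex. The digit is $\xi_u-\xi_{\tilde v}+\rho$, with $0\le u\le V$, $u\ne\tilde v$ and $\rho\in\{0,1,2\}$. We call this a *jump digit*.

A jump digit has absolute value between $8$ and $10^V+2$.

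Two jump digits arising in different copies differ by at least $8$. To see this, note that $\xi_u-\xi_{\tilde v}$ is a multiple of $10$. By uniqueness of decimal expansions, it determines $\tilde v$ when $u\neq \tilde v$.

**Lemma 7.**

(a) If the machine halts on $n$, then $A_nG_w=A'G_{w'}$ for some words $w,w'$ without start edges.

(b) If $A_nG_w(z_0)=A'G_{w'}(z_0')$ for some words $w,w'$ and seeds $z_0,z_0'$, then the machine halts on $n$.

*Proof.* (a) We prove the following by downward induction on $k$, for $s_k\ne s_*$ and either $\varepsilon$. There are paths from $o^\varepsilon_{\nu_k}$ and from $o^{1-\varepsilon}$, with a common endpoint, whose labels $g,g'$ satisfy
$$U_{s_k}g=Lg'.$$
The case $k=\varepsilon=0$ gives (a).

Begin the first path with label $T_{s_k/\mu}F_{\nu_k}$, arriving at $o^\varepsilon$. By (6), the left side is so far $T_{s_{k+1}}CL$. Begin the second path with label $T_{s_{k+1}}$.

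If $s_{k+1}=s_*$, finish the second path with $H$. It also arrives at $o^\varepsilon$, and $LT_{s_*}H=T_{s_*}CL$, as required.

Otherwise continue the second path with $C$, arriving at $o^{1-\varepsilon}_{\nu_{k+1}}$. By (5), the right side is now $T_{s_{k+1}}CU_{s_{k+1}}$. Append the paths given by the statement for $k+1$ and $1-\varepsilon$, with their roles exchanged.

(b) Suppose the run is infinite. The hypothesis is the case $k=\varepsilon=0$ of
$$U_{s_k}\big(\operatorname{val}_{o^\varepsilon_{\nu_k}}(w)\big)=L\big(\operatorname{val}_{o^{1-\varepsilon}}(w')\big).\tag{7}$$
We show that (7) implies the same statement for $k+1$ and $1-\varepsilon$, with words of smaller total length. This is a contradiction.

Read $w$ and $w'$ from the indicated vertices, obtaining $\sigma z$ and $\sigma'z'$ with digits $r$ and $r'$. Then $r$ is $2$ or a jump digit, and $r'$ is $1$ or a jump digit. We have $L(\sigma'z')=\sigma'z''$ with $z''\equiv r'$. So (7) becomes
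$$\sigma z-2\,(s_k/\mu)-\sigma'z''=0 .$$

By Lemma 6, a nonempty subfamily of $r,-2,-r'$ sums to zero. The two readings take place in different copies, so the bounds above show that such a subfamily contains no jump digit. The only possibility is that $r=2$ and the subfamily consists of the first two terms.

Hence $\sigma=s_k/\mu$, and the scaling path in $w$ is followed by the exit edge labelled $F_{\nu_k}$. Let $y$ be the value of the rest of $w$ at $o^\varepsilon$. By (6),
$$s_{k+1}\,C(L(y))=\sigma'z''.$$
Since $C(L(y))\equiv1$ and $r'\neq0$, Lemma 6 gives $r'=1$ and $\sigma'=s_{k+1}$.

So the scaling path in $w'$ spells $s_{k+1}$ and is followed by its exit edge. As the run is infinite, this edge is labelled $C$ and leads to $o^{1-\varepsilon}_{\nu_{k+1}}$. Let $x$ be the value of the rest of $w'$ at that vertex. By (5),
$$s_{k+1}C(L(y))=L(s_{k+1}C(x))=s_{k+1}C(U_{s_{k+1}}(x)).$$
Thus $U_{s_{k+1}}(x)=L(y)$, which is the required instance of (7). ∎

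### 4.3 Proof of Theorem B(1)

If the machine halts on $n$, Lemma 7(a) gives a relation between two words with different first letters.

Conversely, suppose two distinct words have the same product in $\mathrm{PGL}_2(\mathbb Q)$. Cancel their longest common prefix and use the seed $0$. Comparing residues shows that both remaining words are nonempty and that their first edges start at the same vertex $v$. These two edges are distinct.

Suppose $v$ lies in one of the copies, and read both words from $v$. Digits are nonzero, so Lemma 6 shows that the two scaling paths have the same monomial. A scaling path is determined by its first vertex and its monomial, so the two paths coincide. Since the first edges of the words differ, both paths are empty. Then both first edges are the exit edge at $v$, a contradiction.

So $v$ is the start vertex, and Lemma 7(b) shows that the machine halts. Hence the maps $G_e$ are free exactly when the machine does not halt on $n$.

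By the choice of $R$, every $G_e$ maps $[0,M]$ into $(0,M)$. After conjugation by $z\mapsto z/(M-z)$, every generator maps $[0,\infty]$ into $(0,\infty)$. It is therefore represented by a matrix with positive integer entries.

A relation between these matrices is also a relation in $\mathrm{PGL}_2(\mathbb Q)$. In the other direction, suppose words $u,u'$ with different first letters have proportional matrix products. Then $uu'$ and $u'u$ are distinct words with equal matrix products. So the matrices are free exactly when the machine does not halt on $n$. Only the matrix of $A_n$ depends on $n$. ∎

### 4.4 Proof of Theorem B(2)

Let $X$ consist of the $G_e$ other than $A_n$ and $A'$. Put $J(z)=1/z$ and $Y=\{JG^{-1}J:G\in X\}$.

*Claim.* If $W$ is a possibly empty product of members of $X\cup Y$, then $W(0)=G_w(z_0)$ for some word $w$ and seed $z_0$.

By induction, it suffices to show that $JG^{-1}J(Z)\equiv0$ whenever $G\in X$ and $Z=G_w(z_0)$. We have $Z\equiv r$ with $0\le r<M$. The map $G$ sends all $p$-integral rationals into one class $r'$ modulo $p$, with $10\le r'<M$.

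If $G^{-1}(1/Z)$ were $p$-integral, we would have $rr'\equiv1\pmod p$. This is impossible, since $rr'\neq1$ and $0\le rr'<p$. The same holds for $q$. So $G^{-1}(1/Z)$ is $\infty$ or has denominator divisible by $pq$, and its reciprocal is a seed. This proves the claim.

Next, the machine halts on $n$ if and only if
$$A_n^{-1}A'J=W_1JW_2\tag{8}$$
for some possibly empty products $W_1,W_2$ over $X\cup Y$.

If it halts, take $W_1=G_w$ and $W_2=JG_{w'}^{-1}J$ from Lemma 7(a). Conversely, (8) gives $A_nW_1=A'(JW_2^{-1}J)$, and $JW_2^{-1}J$ is again a product over $X\cup Y$. Evaluate at $0$, and apply the claim and Lemma 7(b).

It remains to force exactly one occurrence of $J$. Fix rational matrices representing $J$ and the members of $X\cup Y$. Since $A_n$ is affine with slope $a$, we can represent $A_n^{-1}A'J$ by a computable matrix $N_n$ whose determinant is independent of $n$. Let $S$ be the finite set of primes occurring in all these determinants, and choose a prime $\ell\notin S$.

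Consider the semigroup generated by

- the matrices representing $X\cup Y$;
- the matrix $\ell J$;
- the scalar matrices $-I$ and $m^{\pm1}I$ for $m\in S$.

By comparing determinants, any product equal to $\ell N_n$ uses $\ell J$ exactly once, so it gives (8). Conversely, (8) lifts to a matrix equation up to a rational scalar. By determinants again, this scalar involves only primes in $S$, so the scalar generators supply it.

Thus $\ell N_n$ lies in this fixed semigroup exactly when the machine halts on $n$. ∎

## 5. Four-strand braids: proof of Theorem C

Let
$$A(P_4)=\langle x,a,b,y\mid xa=ax,\ ab=ba,\ by=yb\rangle$$
be the right-angled Artin group of the path on four vertices. We use three published results.

- $A(P_4)$ embeds in $B_4$ (Droms, Lewin and Servatius [9]). This embedding is also the basis of [10].
- The right-angled Artin group of every finite forest embeds in $A(P_4)$ (Kim and Koberda [12]).
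- There is a function $f$ from the positive integers to themselves, with $f(n)/n$ periodic, for which it is undecidable, given $n$, whether $f^k(n)=1$ for some $k\ge1$ (Conway [5]).

By the first two, $A(P_4)*F_r$ embeds in $B_4$ for every $r$, where $F_r$ is the free group of rank $r$. A basis of $F_r$ is free over $A(P_4)$. By Lemma 1, it therefore suffices to find injective automata over $A(P_4)$, with fixed underlying graphs, for which nonempty intersection is undecidable.

Let $\mathcal A$ and $\mathcal B_n$ have successful labels
$$(x\,a^{n_1}b^{f(n_1)}y)\cdots(x\,a^{n_k}b^{f(n_k)}y)\,a\qquad\text{and}\qquad a^n\,\big(xy(ab)^{m_1}\big)\cdots\big(xy(ab)^{m_l}\big),$$
where all parameters are positive integers, with one path for each choice. The factor $a^n$ labels a single edge. The automaton $\mathcal A$ exists because, if $d$ is a period of $f(n)/n$, $1\le i\le d$ and $j\geq 0$, then
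$$a^{i+jd}b^{f(i+jd)}=a^ib^{f(i)}\big(a^db^{f(i+d)-f(i)}\big)^j .$$

Killing $x$ and $b$ retracts $A(P_4)$ onto the free group on $a,y$. The two labels map to
$$a^{n_1}y\cdots a^{n_k}y\,a\qquad\text{and}\qquad a^nya^{m_1}\cdots ya^{m_l}.$$
These images determine the parameters, so both automata are injective. Equality of the two labels forces $k=l$, $n_1=n$, $n_{i+1}=m_i$ and $m_k=1$. The retraction onto the free group on $x,b$ forces $m_i=f(n_i)$ as well. Hence $f^k(n)=1$.

Conversely, these equalities make the two labels equal, because $xa^ib^jy=a^i\,xy\,b^j$. So $|\mathcal A|\cap|\mathcal B_n|\neq\emptyset$ exactly when $f^k(n)=1$ for some $k\ge1$. ∎

## 6. What remains open

Our arguments concern semigroups, and they do not settle membership in finitely generated *subgroups* of $\mathrm{SL}_3(\mathbb Z)$. They also leave open the identity problem in $\mathrm{GL}_2(\mathbb Q)$, freeness for upper triangular $2\times2$ matrices, and freeness for a pair of $2\times 2$ matrices.
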